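\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\by}{\mathbf{y}}

\begin{document}
\title{$L^4$-norms of automorphic forms of square level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an $L^2$-normalised Maa{\ss} newform for $\Gamma_0(N)$ with spectral parameter $t$ and trivial central character. We prove the optimal bound $\lVert f\rVert_4\ll_\varepsilon (N(1+|t|))^\varepsilon$ for every perfect square $N$, uniformly in the primes dividing $N$. The same holds for holomorphic newforms of fixed weight. For general $N$ we lose the fourth root of the squarefree part of $N$. On compact Shimura curves, we show that the $L^4$-norms of newforms of level $p^2$ stay bounded as $p\to\infty$.
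\end{abstract}

\maketitle

\section{Introduction}

The $L^4$-norm of an $L^2$-normalised cusp form measures how strongly its mass concentrates, and it is expected to grow more slowly than any power of the level and the eigenvalue. For Hecke--Maa{\ss} forms on $\mathrm{SL}_2(\Z)$ this was proved by Ki \cite{Ki}, and Zhu \cite{Zhu} has since shown that the fourth moment tends to the Gaussian value $3$. Fischer \cite{Fis} proved the analogue of Ki's bound in the depth aspect, that is, for newforms of level $p^n$ with bounded spectral parameters and $p$ a fixed odd prime. His estimate contains a factor $p^{10}$. It therefore gives no information in the \emph{horizontal aspect}, where the exponent is small and the prime grows.

In this paper we prove the optimal bound for all square levels, simultaneously in the horizontal, depth and eigenvalue aspects. By a newform we mean either a Maa{\ss} newform of weight $0$ and eigenvalue $\frac14+t^2$, in which case we put $T:=1+|t|$, or the function $y^{k/2}F(z)$ attached to a holomorphic newform $F$ of fixed weight $k$, in which case we put $T:=1$. All norms are taken with respect to probability measures.

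\begin{theorem}\label{main}
Let $f$ be an $L^2$-normalised newform for $\Gamma_0(N)$ with trivial central character, and write $N=N_0M^2$ with $N_0$ squarefree. Then, for any $\varepsilon>0$,
\[
\lVert f\rVert_4\ll_\varepsilon N_0^{1/4}(NT)^\varepsilon .
\]
In particular, $\lVert f\rVert_4\ll_\varepsilon (NT)^\varepsilon$ whenever $N$ is a perfect square.
\end{theorem}

The case $N=1$ is Ki's theorem. For $N=p^n$ we obtain Fischer's bound with $p^{10}$ replaced by $1$ or $p^{1/4}$, according as $n$ is even or odd, and we also obtain the extensions to $p=2$ and to unbounded eigenvalue proposed in \cite{Fis}. The main new cases are the horizontal ones, such as $N=p^2$ with $p\to\infty$, where interpolation with Saha's sup-norm bound \cite{Sah} gives only $p^{1/4+\varepsilon}$. Another example is the family of quadratic twists of a fixed newform $g$. Here $N_0$ divides the level of $g$, so $\lVert g\otimes\chi\rVert_4\ll_{g,\varepsilon}q^\varepsilon$ for every quadratic character $\chi$ of conductor $q$. By H\"older's inequality, all newforms of square level satisfy
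\[
(NT)^{-\varepsilon}\ll_\varepsilon\lVert f\rVert_r\ll_\varepsilon (NT)^{\varepsilon}\qquad\text{for }1\le r\le 4 .
\]

When $M$ is squarefree, our local estimate also applies to compact quotients, where no Fourier expansion is available.

\begin{theorem}\label{compact}
Let $\mathbf B$ be an indefinite quaternion division algebra over $\Q$, and let $M$ be squarefree and coprime to its discriminant. Let $f$ be an $L^2$-normalised newform of level $M^2$ on $\mathbf B^\times$ with trivial central character, whose weight and Laplace eigenvalue are at most $A$ in absolute value. Then $\lVert f\rVert_4\ll_{\mathbf B,A}C^{\omega(M)}$, where $C$ is an absolute constant and $\omega(M)$ is the number of primes dividing $M$. In particular, $\lVert f\rVert_4\ll_{\mathbf B,A}1$ at level $p^2$.
\end{theorem}

For Maa{\ss} forms of level $p^2$ that are principal series at $p$, Marshall \cite{Mar} proved an analogue of Sogge's $L^r$-bounds. It gives $\lVert f\rVert_4\ll p^{1/8}$, and its exponent changes slope at $r=6$. Interpolating Theorem \ref{compact} with his sup-norm bound gives $\lVert f\rVert_r\ll p^{\max\{0,\,1/2-2/r\}}$, which is stronger for all $2<r<6$.

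The horizontal problem has usually been approached through Watson's triple product formula \cite{Wat}. At prime level $p$, Blomer \cite{Blo} obtained the optimal bound on average over $f$. For individual forms, Liu, Masri and Young \cite{LMY} obtained $p^{1/8+\varepsilon}$, and Buttcane and Khan \cite{BK} obtained $p^{1/16-\delta}$ for holomorphic forms of large fixed weight.

We begin instead as Ki and Fischer do, by integrating over a Siegel domain, applying Parseval's identity and using a fourth moment bound for Hecke eigenvalues. At each relevant place this leads to integrals of the shape
\begin{equation}\label{fourfold}
\int W(m_1y)W(m_2y)\overline{W(m_3y)W(m_4y)}\,d^\times y,\qquad m_1+m_2=m_3+m_4,
\end{equation}
where $W$ is a Whittaker function. As in Zygmund's $L^4$-bound on the torus \cite{Zyg}, one wants only the terms with $m_1m_2$ close to $m_3m_4$ to matter. Ki and Fischer show this by inserting asymptotic or explicit formulas for $W$ and analysing the phase. Our argument differs in two ways.

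\begin{enumerate}[(i)]
\item We do not estimate the integrals \eqref{fourfold} individually. At level $p^2$ they are complete exponential sums modulo $p$, and square-root cancellation in each of them would still lose a factor $p^{1/2}$ in $\lVert f\rVert_4^4$. We fix $h=m_1+m_2$ and bound them together, as the matrix of a Hermitian form.
\item We use an exact formula for the product $W(m_1y)W(m_2y)$. It expresses this product as a Fourier transform in the variable $y^2$. Up to a phase depending only on $h$, the function being transformed is essentially a single function dilated by $m_1m_2$, so Plancherel's theorem gives the required orthogonality.
\end{enumerate}
At the real place, the formula in (ii) is a rotated form of Macdonald's classical identity for a product of two $K$-Bessel functions. Its $p$-adic counterpart is Theorem \ref{product}. It holds for every prime and every unitary representation of $\PGL_2(\Q_p)$ of conductor at least $p^2$, and its proof does not distinguish between types of representation. The main tool is the $p$-adic Bessel function \cite{Sou,Bar}. The appearance of the variable $y^2$ is reminiscent of the Bessel identities of Baruch and Mao \cite{BM}, although we do not use them.

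\begin{remark}
We do not remove the factor $N_0^{1/4}$. At a prime dividing $N$ exactly once, the local integrals exhibit no cancellation. For squarefree $N$, Theorem \ref{main} is therefore weaker in the level aspect than the results quoted above. We also make no claim about uniformity in the weight of a holomorphic form.
\end{remark}

\subsection{Structure of the paper}
Sections \ref{sec:classical} and \ref{sec:adelic} contain the global input and the Fourier expansion. In Section \ref{sec:unfolding} we state two local estimates, Propositions \ref{arch} and \ref{padic}, and deduce Theorem \ref{main} from them. The first estimate is proved in Section \ref{sec:arch}. Section \ref{sec:product} contains the $p$-adic product formula, and Section \ref{sec:padic} derives the second estimate from it. Theorem \ref{compact} is proved in Section \ref{sec:compact}.

\subsection{Asymptotic notation}
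Implied constants may depend on $\varepsilon$, on the weight $k$, and on any parameter shown as a subscript. They never depend on $N$, $t$ or a prime $p$. We write $A\prec B$ if $A\ll_\varepsilon (NT)^\varepsilon B$ for every $\varepsilon>0$. A congruence between $p$-adic units modulo $p^j$ is vacuous when $j\le0$.

\section{Classical automorphic forms}\label{sec:classical}

Let $\lambda(m)\in\R$ be the normalised Hecke eigenvalues of $f$. For $y>0$ put
\[
W(y):=\begin{cases}(y\cosh\pi t)^{1/2}K_{it}(y)&\text{if $f$ is a Maa{\ss} form},\\ y^{k/2}e^{-y}&\text{if $f$ is holomorphic}.\end{cases}
\]
Then
\[
f(x+iy)=\sum_\pm\rho_\pm\sum_{m\ge1}\frac{\lambda(m)}{\sqrt m}\,W(2\pi my)\,e^{\pm2\pi imx},
\]
and the theorem of Hoffstein and Lockhart \cite{HL} gives $\rho_\pm\prec1$. Since $|\operatorname{Im}t|\le\frac12$, we have $|K_{it}(y)|\le K_{1/2}(y)=(\pi/2y)^{1/2}e^{-y}$. Hence in all cases
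\begin{equation}\label{crude}
W(y)\ll e^{2T-y/2}.
\end{equation}

We also need the standard estimate
\begin{equation}\label{fourth}
\sum_{m\le X,\ (m,N)=1}\lambda(m)^4\ll_\varepsilon X(XNT)^\varepsilon .
\end{equation}
We recall why it is uniform in $N$. If $f$ is dihedral, then $|\lambda(m)|$ is at most the number of divisors of $m$. Otherwise the symmetric square lift $\Pi$ of $f$ is cuspidal \cite{GJ}, and $\lambda(p)^4\le2+2\lambda_\Pi(p)^2$ for $p\nmid N$. The Kim--Sarnak bound $|\lambda(p^j)|\le(j+1)p^{7j/64}$ \cite{Kim} shows that $\sum_p\sum_{j\ge2}\lambda(p^j)^4p^{-j}\ll1$. As $\log L(s,\Pi\times\widetilde\Pi)$ has non-negative coefficients, we get
\[
\sum_{(m,N)=1}\frac{\lambda(m)^4}{m^{1+\varepsilon}}\ll\exp\Big(\sum_{p\nmid N}\frac{\lambda(p)^4}{p^{1+\varepsilon}}\Big)\ll_\varepsilon L(1+\varepsilon,\Pi\times\widetilde\Pi)^2 .
\]
The right-hand side is $\prec1$ by Li's bound at the edge of the critical strip \cite[Theorem 2]{Li}, and \eqref{fourth} follows.

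\section{Adelisation and balancing}\label{sec:adelic}

Let $G=\PGL_2$, $K_p=G(\Z_p)$ and $K=\prod_pK_p$, with probability Haar measures on the compact groups. Put
\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad w=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
Let $\psi=\prod_v\psi_v$ be the standard character of $\A/\Q$. Let $\varphi$ be the adelic lift of $f$, and let $\otimes_v\pi_v$ be the representation it generates.

\subsection{The Kirillov model}
Fix $p\mid N$ and drop it from the notation for $\pi_p$ and $\psi_p$. Write $\OO=\Z_p$, $U=\Z_p^\times$ and $\zeta=(1-1/p)^{-1}\le2$. The measure $dy$ gives $\OO$ volume $1$, and $d^\times y=\zeta\,dy/|y|$ gives $U$ volume $1$. We realise $\pi$ in its Kirillov model. This is a space of locally constant functions on $\Q_p^\times$ containing $C_c^\infty(\Q_p^\times)$, on which
\[
(\pi(n(x)a(u))\xi)(y)=\psi(xy)\xi(uy),
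\]
and the norm of $L^2(\Q_p^\times,d^\times y)$ is invariant.

Let $p^n\,\|\,N$. The vectors fixed by the usual subgroup $K_0(p^n)\subset K_p$ form a line, spanned by the newvector $\xi_0$ with $\xi_0(1)=1$. Since the central character is trivial, we have \cite[Sections 2.4 and 3.1]{Sch}
\begin{equation}\label{newvector}
\xi_0=\one_U\ \ (n\ge2),\qquad |\xi_0(y)|=|y|\one_\OO(y)\ \ (n=1),\qquad \pi(w)\xi_0=\pm\pi(a(p^n))\xi_0 .
\end{equation}

Put $n_1=\lfloor n/2\rfloor$ and $n_2=\lceil n/2\rceil$. As in \cite{Mar,Sah,Fis}, we work with the balanced vector $\xi_b:=\pi(a(p^{n_2}))\xi_0$, and we define
\[
\Phi_k(m):=(\pi(k)\xi_b)(p^{-n_2}m)\qquad(k\in K_p,\ m\in\Q_p^\times).
\]
Each vector $\pi(k)\xi_b$ is fixed by the principal congruence subgroup of level $p^{n_2}$. Invariance under $n(p^{n_2}\OO)$ and $a(1+p^{n_2}\OO)$ gives
\begin{equation}\label{support}
\Phi_k(m)=0\quad(m\notin\OO),\qquad |\Phi_k(m)|^2\le p^{n_2}\lVert\xi_0\rVert^2\le2p^{n_2}.
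\end{equation}

\subsection{Whittaker expansion}
Let $Q:=\prod_{p\mid N}p^{n_2}$. Then $M=\prod_{p\mid N}p^{n_1}$ and $Q=N_0M$. Let $\varphi_b$ be the right translate of $\varphi$ by $(a(p^{n_2}))_{p\mid N}$. Strong approximation and the usual fundamental domain for $\mathrm{SL}_2(\Z)$ give
\begin{equation}\label{siegel}
\lVert f\rVert_4^4=\lVert\varphi_b\rVert_4^4\ll\int_{1/2}^\infty\int_K\int_{\A/\Q}|\varphi_b(n(x)a(y)k)|^4\,dx\,dk\,\frac{dy}{y^2},
\end{equation}
where $a(y)$ is placed at the real place. By \eqref{support}, the frequencies in the Whittaker expansion lie in $Q^{-1}\Z$. We write them as $\pm dm/Q$ with $d\mid N^\infty$, $m\ge1$ and $(m,N)=1$. Then $\varphi_b(n(x)a(y)k)$ equals
\begin{equation}\label{expansion}
\sum_\pm\rho_\pm\sum_{d\mid N^\infty}\sum_{(m,N)=1}\frac{\lambda(m)}{\sqrt m}\,\psi\Big(\pm\frac{dmx}{Q}\Big)W(\theta_\infty my)\prod_{p\mid N}\Phi_{k_p}(\theta_pm),
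\end{equation}
where $\theta_\infty:=2\pi d/Q$ and $\theta_p:=\pm p^{n_2}d/Q$. Note that $v_p(\theta_p)=v_p(d)$.

\section{Unfolding}\label{sec:unfolding}

\subsection{The local estimates}
For pairs $\bm=(m_1,m_2)$ and $\bm'=(m_3,m_4)$, define
\begin{align*}
I_\infty(\bm,\bm')&:=\int_{1/2}^\infty W(m_1y)W(m_2y)\overline{W(m_3y)W(m_4y)}\,\frac{dy}{y^2},\\
I_p(\bm,\bm')&:=\int_{K_p}\Phi_k(m_1)\Phi_k(m_2)\overline{\Phi_k(m_3)\Phi_k(m_4)}\,dk .
\end{align*}
On any finite set $\mathcal S$ of pairs, these are positive semi-definite matrices. We say that such a matrix $I$ is \emph{dominated} by a function $E\colon\mathcal S^2\to[0,\infty)$ if there is a Hermitian matrix $I'$ such that $I'-I$ is positive semi-definite and $|I'|\le E$ entrywise. Domination is preserved under sums. Moreover, if finitely many positive semi-definite matrices $I_v$ are dominated by $E_v$, then for all complex numbers $c_\bm$,
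\begin{equation}\label{schur}
\sum_{\bm,\bm'}c_\bm\overline{c_{\bm'}}\prod_vI_v(\bm,\bm')\le\sum_{\bm,\bm'}|c_\bm c_{\bm'}|\prod_vE_v(\bm,\bm').
\end{equation}
Indeed, entrywise products of positive semi-definite matrices are positive semi-definite, so the left-hand side does not decrease as we replace the $I_v$ by the $I_v'$ one at a time.

\begin{proposition}\label{arch}
Suppose that $f$ is a Maa{\ss} form with $t\ge1$, and let $0<\eta\le\frac14$. Let $\mathcal S$ be a finite set of pairs of positive real numbers with a common sum $h$. Then $I_\infty$ is dominated on $\mathcal S$ by
\[
O_\eta(h^{4\eta})\,\one\Big[\,\Big|\log\frac{m_1m_2}{m_3m_4}\Big|\le\frac1T\,\Big].
\]
\end{proposition}

\begin{proposition}\label{padic}
Let $p^n\,\|\,N$ with $n\ge1$. Let $\mathcal S$ be a finite set of pairs of elements of $\Q_p^\times$ on which $m_1+m_2$ and $|m_1m_2|$ are constant, and suppose that $v_p(m_1+m_2)=e$ with $0\le e<\infty$. Then $I_p$ is dominated on $\mathcal S$ by
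\[
O(n^3)\sum_{\ell=0}^{n_1}p^{\ell-n_1}\,\one\Big[\frac{m_1m_2}{m_3m_4}\equiv1\bmod p^{\ell-e}\Big],
\]
with an absolute implied constant.
\end{proposition}

We now deduce Theorem \ref{main} from these two propositions.

\subsection{Dyadic decomposition}
Fix $\varepsilon>0$ and let $Y:=10T(NT)^\varepsilon$. If $dm/Q>Y$ and $y\ge\frac12$, then \eqref{crude} gives $W(\theta_\infty my)\ll e^{-dm/2Q}$. The other factors in \eqref{expansion} are polynomially bounded in $NTm$, so these terms contribute $O_\varepsilon(1)$ to $\varphi_b$.

We split the remaining terms according to the sign, the value of $d$, and a dyadic range $X\le m<2X$ with $X\ge1$. For each odd $p\mid N$ we split further according to whether $m$ is congruent to one of $1,\dots,\frac{p-1}2$ modulo $p$. If $N$ is even we also fix $m$ modulo $4$. The number of $d\mid N^\infty$ with $d\le QY$ is $\prec1$, so the number of pieces is $\prec1$. In each piece, $m$ runs over a set $\mathcal M\subset[X,2X)$ of integers coprime to $N$, and
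\begin{equation}\label{piece}
dX\le QY,\qquad v_p(m_1+m_2)=v_p(2)\quad\text{for all }p\mid N\text{ and }m_1,m_2\in\mathcal M .
\end{equation}
Let $\mathcal N$ be the integral in \eqref{siegel} with $\varphi_b$ replaced by one piece, omitting the factor $\rho_\pm$. By the triangle inequality, it suffices to prove that $\mathcal N\prec N_0Y/T$.

\subsection{Counting}
Let $\mathcal S_h$ be the set of $\bm\in\mathcal M^2$ with $m_1+m_2=h$, and put $c_\bm=\lambda(m_1)\lambda(m_2)/\sqrt{m_1m_2}$. Parseval's identity on $\A/\Q$ gives
\[
\mathcal N=\sum_h\sum_{\bm,\bm'\in\mathcal S_h}c_\bm c_{\bm'}\,I_\infty(\theta_\infty\bm,\theta_\infty\bm')\prod_{p\mid N}I_p(\theta_p\bm,\theta_p\bm').
\]
The archimedean factor is dominated by a function which is $\prec1$ and is supported where $|m_1m_2-m_3m_4|\le6X^2/T$. For $T>2$ this follows from Proposition \ref{arch} with $\eta$ small, because $\theta_\infty h\ll Y$. For $T\le2$ the support condition is automatic, and $I_\infty\ll1$ by \eqref{crude}.

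By \eqref{piece}, Proposition \ref{padic} applies at each $p\mid N$ with $e=v_p(2d)$. The product of the resulting bounds is
\[
\prec\sum_{L\mid M}\frac LM\,\one\big[L\mid 2d(m_1m_2-m_3m_4)\big].
\]
Now apply \eqref{schur} and the inequality $4|\lambda(m_1)\cdots\lambda(m_4)|\le\sum_i\lambda(m_i)^4$. By symmetry, we need only keep the term $\lambda(m_1)^4$. Write $m_3=m_1+a$ and $m_4=m_1+b$, so that $m_2=m_1+a+b$ and $m_3m_4-m_1m_2=ab$. Using \eqref{fourth}, we obtain
\[
\mathcal N\prec\frac1X\sum_{L\mid M}\frac LM\,\#\Big\{(a,b)\in\Z^2:\ |a|,|b|\le X,\ |ab|\le\frac{6X^2}T,\ L\mid2dab\Big\}.
\]
There are $O(X)$ pairs with $ab=0$. For the others, $ab$ is a non-zero multiple of $L/(L,2d)$, so it takes $O(dX^2/LT)$ values. Each value arises from $\prec1$ pairs by the divisor bound. Therefore
\[
\mathcal N\prec\sum_{L\mid M}\frac LM\Big(1+\frac{dX}{LT}\Big)\prec1+\frac{QY}{MT}\ll\frac{N_0Y}{T}.
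\]
This proves Theorem \ref{main}, subject to the two propositions.

\section{The proof of Proposition \ref{arch}}\label{sec:arch}

In this section $d^\times y=dy/y$. Put $\kappa(z):=e^{-z}K_{it}(z)$. For fixed $t\ge1$ and $|\arg z|\le\pi$, this function is bounded near $0$ and is $O_t(|z|^{-1/2}|e^{-2z}|)$ as $z\to\infty$. We use these bounds only to justify convergence and changes of contour.

\begin{lemma}\label{macdonald}
Let $m_1,m_2>0$, $h=m_1+m_2$ and $P=m_1m_2$. For $0<\operatorname{Re}s<\frac12$,
\begin{multline*}
\cosh(\pi t)\int_0^\infty K_{it}(m_1y)K_{it}(m_2y)\,y^{2s}\,d^\times y\\
=2^{s-3}\Gamma(s)\sum_\pm e^{\mp\pi is/2}\int_0^\infty e^{\pm ih^2r/2}\kappa(\pm iPr)\,r^s\,d^\times r .
\end{multline*}
\end{lemma}

\begin{proof}
After a change of variables, Macdonald's formula \cite[10.32.18]{DLMF} reads
\[
K_{it}(m_1y)K_{it}(m_2y)=\frac12\int_0^\infty e^{-y^2/2u}\,e^{-h^2u/2}\,e^{Pu}K_{it}(Pu)\,d^\times u .
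\]
We have $\int_0^\infty e^{-y^2/2u}y^{2s}\,d^\times y=\frac12\Gamma(s)(2u)^s$. The continuation formula \cite[10.34.2]{DLMF} gives $2\cosh(\pi t)K_{it}(z)=\sum_\pm K_{it}(ze^{\pm\pi i})$. Hence the left-hand side of the lemma equals
\[
2^{s-3}\Gamma(s)\sum_\pm\int_0^\infty e^{-h^2u/2}\kappa(Pue^{\pm\pi i})\,u^s\,d^\times u .
\]
Since $h^2/2-2P=(m_1-m_2)^2/2\ge0$, each integrand is $O(|u|^{\operatorname{Re}s-1/2})$ as $u\to\infty$ in the sector $0\le\mp\arg u\le\pi/2$. It is $O(|u|^{\operatorname{Re}s})$ as $u\to0$. Thus both integrals converge absolutely, and we may move them to the rays $u=re^{\mp\pi i/2}$.
\end{proof}

Let $\sigma=\frac12-\eta$, write $s=\sigma+i\tau$, and let $c_\bm$ be complex numbers indexed by $\mathcal S$. Since $y^{-1}\le2y^{-4\eta}$ for $y\ge\frac12$, the Hermitian form attached to $I_\infty$ is at most twice
\[
\mathcal Q:=\int_0^\infty\Big|\sum_\bm c_\bm P_\bm^{1/2}\cosh(\pi t)K_{it}(m_1y)K_{it}(m_2y)\Big|^2y^{4\sigma}\,d^\times y,
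\]
where $P_\bm=m_1m_2$. Stirling's formula gives $\Gamma(s)e^{\mp\pi is/2}\ll1$. We apply Plancherel's theorem for the Mellin transform to both sides of Lemma \ref{macdonald}. The factor $e^{\pm ih^2r/2}$ has modulus one and is the same for all $\bm$, so
\begin{align*}
\mathcal Q&\ll\sum_\pm\int_0^\infty\Big|\sum_\bm c_\bm P_\bm^{1/2}\kappa(\pm iP_\bm r)\Big|^2r^{2\sigma}\,d^\times r\\
&=\frac1{2\pi}\sum_\pm\int_\R\Big|\sum_\bm c_\bm P_\bm^{\eta-i\tau}\Big|^2|\widetilde\kappa_\pm(s)|^2\,d\tau,
\end{align*}
where
\[
\widetilde\kappa_\pm(s):=\int_0^\infty\kappa(\pm ir)r^s\,d^\times r=e^{\mp\pi is/2}\,\frac{\sqrt\pi}{2^s}\,\frac{\Gamma(s+it)\Gamma(s-it)}{\Gamma(s+\frac12)} .
\]
The last equality follows by rotating the contour to the positive axis and using \cite[6.621.3]{GR}. Stirling's formula now gives
\[
|\widetilde\kappa_\pm(s)|^2\ll\frac{e^{-2\pi\max\{t-|\tau|,0\}}\,(1+|\tau|)^{2\eta-1}}{(1+|\tau+t|)^{2\eta}(1+|\tau-t|)^{2\eta}}\ll\frac{T^{2\eta}}{(T+|\tau|)^{1+2\eta}} .
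\]
With $T_j=2^jT$, the last expression is
\[
\ll\sum_{j\ge0}\frac{2^{-2\eta j}}{T_j}\Big(\frac{\sin(\tau/2T_j)}{\tau/2T_j}\Big)^2 .
\]
Opening the square and integrating in $\tau$, we find that
\[
\mathcal Q\ll\sum_{\bm,\bm'}c_\bm\overline{c_{\bm'}}\,(P_\bm P_{\bm'})^\eta\sum_{j\ge0}2^{-2\eta j}\max\Big\{0,\,1-T_j\Big|\log\frac{P_\bm}{P_{\bm'}}\Big|\Big\}.
\]
Since $P_\bm\le h^2$, this proves Proposition \ref{arch}.

\section{A product formula for the Whittaker newvector}\label{sec:product}

We return to the local notation of Section \ref{sec:adelic} and assume that $n\ge2$, so that $\xi_0=\one_U$. For $x\in\Q_p$ define
\[
V_x:=\pi(wn(x))\xi_0 .
\]
We use one further fact about $\pi$, namely the existence of its Bessel function \cite{Sou}; see also \cite{Bar,Cog}. This is a locally constant function $J$ on $\Q_p^\times$ such that
\begin{equation}\label{bessel}
(\pi(w)\xi)(y)=\int_{\Q_p^\times}J(yz)\xi(z)\,d^\times z\qquad\text{for all }\xi\in C_c^\infty(\Q_p^\times).
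\end{equation}
The operator $\pi(w)$ is a unitary involution, hence self-adjoint, so $J$ is real. Consequently
\begin{equation}\label{V}
V_x(y)=\int_UJ(yz)\psi(xz)\,d^\times z,\qquad\overline{V_{-x}}=V_x,\qquad V_x(uy)=V_{x/u}(y)\quad(u\in U).
\end{equation}
We normalise the Fourier transform by $\widehat{\mathcal G}(s)=\int\mathcal G(z)\psi(-sz)\,dz$.

\begin{theorem}\label{product}
Let $1\le\ell\le n/2$ and $|x|=p^\ell$. For $y_1,y_2\in\Q_p^\times$ there is a decomposition
\[
V_x(y_1)V_x(y_2)=\sum_{j=0}^\ell F_j(x;y_1,y_2)
\]
with the following properties.
\begin{enumerate}
\item If $|y_1+y_2|>p^{n-\ell+j}$, then $F_j=0$.
\item We have $|F_0|\le1$.
\item Let $1\le j\le\ell$, and put $H=p^j(y_1+y_2)$, $\Delta=p^j(y_1-y_2)$, $P=p^{2j}y_1y_2$ and $\tau_0=p^{\ell-j}/2$. Then
\begin{equation}\label{Fj}
F_j=\zeta p^j\int_{x\sigma\in p^{-j}+\OO}\psi(H\sigma/2)\,\mathcal G(\sigma^2/4)\,d\sigma .
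\end{equation}
Here $\mathcal G$ is a locally constant function supported in $\tau_0^2+\OO$, which depends on $x$ only through $\ell$. For $s\ne0$ it satisfies
\begin{equation}\label{Ghat}
\widehat{\mathcal G}(s)=\zeta^{-1}\one_{|s|\le p^{n-j}}\;g(s,\Delta)\,\psi\Big(\frac{H^2}{4s}\Big)\,\psi\Big(-\frac Ps\Big)V_s(P),
\end{equation}
where $g(s,\Delta):=\int_{\tau_0+\OO}\psi\big(-s(\tau-\Delta/2s)^2\big)\,d\tau$.
\end{enumerate}
\end{theorem}

The last three factors in \eqref{Ghat} correspond to $e^{-h^2u/2}e^{Pu}K_{it}(Pu)$ in Macdonald's formula.

\begin{proof}
For a compact open set $\Omega\subset G(\Q_p)$, put
\[
\pi(\Omega):=\frac1{\operatorname{vol}K_0(p^n)}\int_\Omega\pi(\gamma)\,d\gamma .
\]
By admissibility this operator has finite rank. It is given by integration against a locally constant kernel on $\Q_p^\times\times\Q_p^\times$, and this kernel is determined by the action on $C_c^\infty(\Q_p^\times)$.

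Take $\Omega=wn(x)K_0(p^n)n(x)w$. Since $\pi(K_0(p^n))$ is the orthogonal projection onto the line spanned by the unit vector $\xi_0$, the kernel of $\pi(\Omega)$ is
\[
V_x(y_1)\overline{V_{-x}(y_2)}=V_x(y_1)V_x(y_2).
\]
We have
\[
n(-x)w\begin{pmatrix}A&B\\C&D\end{pmatrix}wn(-x)=\begin{pmatrix}D-xB&C-x(A+D)+x^2B\\B&A-xB\end{pmatrix}.
\]
As $|x|^2\le p^n$, it follows that $\Omega$ is the image in $G(\Q_p)$ of the matrices with
\begin{equation}\label{Omega}
A,D\in U,\qquad B\in p^n\OO,\qquad C\in x(A+D)+\OO .
\end{equation}
Let $\Omega_0$ be the part of $\Omega$ where $|C|\le1$, and for $1\le j\le\ell$ let $\Omega_j$ be the part where $|C|=p^j$. These compact open sets partition $\Omega$. We define $F_j$ to be the kernel of $\pi(\Omega_j)$.

\medskip\noindent
(1) On $\Omega_j$ we have $|C|\le p^j$ and $|A+D|\le p^{j-\ell}$. Moreover,
\[
n(\beta)\begin{pmatrix}A&B\\C&D\end{pmatrix}n(\beta)=\begin{pmatrix}A+\beta C&B+\beta(A+D)+\beta^2C\\C&D+\beta C\end{pmatrix}.
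\]
If $|\beta|\le p^{\ell-j-n}$, then $|x\beta C|\le1$, $|\beta(A+D)|\le p^{-n}$ and $|\beta^2C|\le p^{-n}$. Thus $n(\beta)\Omega_jn(\beta)=\Omega_j$, and so $F_j=\psi(\beta(y_1+y_2))F_j$ for all such $\beta$. This proves (1).

\medskip\noindent
(2) We have $\Omega_0=a(-1)K'$, where $K'$ is the subgroup of $wK_0(p^n)w$ defined by $A\equiv D\bmod p^\ell$. Its index is $\iota:=[U:1+p^\ell\OO]$. If $(\xi_i)$ is an orthonormal basis of the $K'$-fixed vectors, then
\[
F_0=\iota^{-1}\sum_i\xi_i(-y_1)\overline{\xi_i(y_2)} .
\]
Every $K'$-fixed vector $\xi$ is invariant under $a(1+p^\ell\OO)$, so $|\xi(y)|^2\le\iota\lVert\xi\rVert^2$. By duality, $\sum_i|\xi_i(y)|^2\le\iota$ for every $y$. Now (2) follows from the Cauchy--Schwarz inequality.

\medskip\noindent
(3) On the big Bruhat cell write $\gamma=n(\alpha_1)a(\delta)wn(\alpha_2)$, with Haar measure $|\delta|^{-2}d\alpha_1\,d\alpha_2\,d\delta$. The coset $wK_0(p^n)$ is given by $\alpha_1\in p^n\OO$, $\alpha_2\in\OO$, $\delta\in U$, so it has volume $\zeta^{-1}p^{-n}$. By \eqref{bessel}, $\pi(\gamma)$ acts on $C_c^\infty(\Q_p^\times)$ through the kernel $\psi(\alpha_1y_1+\alpha_2y_2)J(\delta y_1y_2)$.

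Substitute $\alpha_i=p^ju_i$ and $\delta=p^{2j}z$, so that
\[
\gamma=\begin{pmatrix}u_1&p^j(z+u_1u_2)\\p^{-j}&u_2\end{pmatrix}\quad\text{in }G(\Q_p).
\]
By \eqref{Omega}, the set $\Omega_j$ is described by
\[
u_1,u_2\in\OO,\quad z\in U,\quad z+u_1u_2\in p^{n-j}\OO,\quad x(u_1+u_2)\in p^{-j}+\OO .
\]
These conditions force $u_1,u_2\in U$, because $n-j\ge1$. The measure on this set is $du_1\,du_2\,dz$. Define a function supported in $U$ by
\[
\mathcal J(z'):=p^{n-j}\int_{U\cap(z'+p^{n-j}\OO)}J(Pz)\,dz .
\]
Since $\Omega_j$ is a compact subset of the big cell, Fubini's theorem gives
\[
F_j=\zeta p^j\iint_{\substack{u_1,u_2\in\OO\\x(u_1+u_2)\in p^{-j}+\OO}}\psi\big(p^j(y_1u_1+y_2u_2)\big)\,\mathcal J(-u_1u_2)\,du_1\,du_2 .
\]
Now put $u_1=\sigma/2+\tau$ and $u_2=\sigma/2-\tau$. This substitution preserves the measure. The condition $x\sigma\in p^{-j}+\OO$ forces $\sigma\in p^{\ell-j}U$, and then $u_1,u_2\in\OO$ is equivalent to $\tau\in\tau_0+\OO$. This is true for $p=2$ as well. We obtain \eqref{Fj} with
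\[
\mathcal G(z):=\int_{\tau_0+\OO}\psi(\Delta\tau)\,\mathcal J(\tau^2-z)\,d\tau .
\]
Since $2\tau_0\in\OO$, this function is supported in $\tau_0^2+\OO$. Finally,
\[
\widehat{\mathcal G}(s)=\int_{\tau_0+\OO}\psi(\Delta\tau-s\tau^2)\,d\tau\cdot\int\mathcal J(z)\psi(sz)\,dz .
\]
The first factor is $\psi(\Delta^2/4s)g(s,\Delta)$. By \eqref{V}, the second is $\zeta^{-1}\one_{|s|\le p^{n-j}}V_s(P)$. As $\Delta^2=H^2-4P$, this gives \eqref{Ghat}.
\end{proof}

\section{The proof of Proposition \ref{padic}}\label{sec:padic}

In the next three lemmas we keep the assumption $n\ge2$. We first treat the two factors of \eqref{Ghat} that vary with the pair $(y_1,y_2)$ when its sum is fixed.

\begin{lemma}\label{gauss}
Let $|s|\ge1$. Then $g(s,\Delta)$ vanishes unless $\Delta\in s\OO$, it depends only on $\Delta$ modulo $2s\OO$, and $|g(s,\Delta)|^2\le2/|s|$.
\end{lemma}

\begin{proof}
The second claim is clear from the definition. Up to a factor of modulus one, $g$ equals $\int_{\tau_0+\OO}\psi(\Delta\tau-s\tau^2)\,d\tau$. Translating $\tau$ by $\beta\in s^{-1}\OO$ multiplies the integrand by $\psi(\Delta\beta)$, which gives the first claim. For the last, write
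\[
|g|^2=\int_\OO\psi(\Delta\beta-s\beta^2)\int_{\tau_0+\OO}\psi(-2s\beta\tau)\,d\tau\,d\beta .
\]
The inner integral vanishes unless $2s\beta\in\OO$, so $|g|^2\le|2s|^{-1}\le2/|s|$.
\end{proof}

\begin{lemma}\label{orthogonality}
Let $0\le i<n$, and let $P_\nu\in\Q_p^\times$ be finitely many elements of the same absolute value. For all complex numbers $c_\nu$,
\[
\int_{|s|=p^i}\Big|\sum_\nu c_\nu\,\psi\Big(-\frac{P_\nu}s\Big)V_s(P_\nu)\Big|^2d^\times s\le\zeta\sum_{P_\nu/P_{\nu'}\equiv1\bmod p^{n-i}}c_\nu\overline{c_{\nu'}} .
\]
\end{lemma}

\begin{proof}
Write $P_\nu=P_0r_\nu$ with $r_\nu\in U$. Put $s_0=p^{-i}$ and $\xi=\pi(n(-1/s_0)wn(s_0))\xi_0$. For $s=s_0u$ with $u\in U$, \eqref{V} gives $\psi(-P_\nu/s)V_s(P_\nu)=\xi(r_\nu P_0/u)$. Extending the integration from $P_0U$ to $\Q_p^\times$ and applying the unitary operator $\pi(w)$, we see that the left-hand side is at most
\[
\Big\lVert\sum_\nu c_\nu\pi(a(r_\nu))\xi\Big\rVert^2=\Big\lVert\sum_\nu c_\nu\pi(a(r_\nu^{-1}))\pi(w)\xi\Big\rVert^2 .
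\]
In $G(\Q_p)$ we have $wn(-1/s_0)wn(s_0)=n(-s_0)a(-s_0^2)w$. Hence \eqref{newvector} gives
\[
(\pi(w)\xi)(y)=\pm\psi(-s_0y)\one_U(p^ns_0^2y).
\]
The last norm squared therefore equals $\int_U|\sum_\nu c_\nu\psi(-p^{i-n}u/r_\nu)|^2\,d^\times u$. We extend this integral from $U$ to $\OO$ and use orthogonality of additive characters.
\end{proof}

\begin{lemma}\label{shell}
Let $1\le\ell\le n/2$ and $e\ge0$. Let $\mathcal S$ be a finite set of pairs $\by=(y_1,y_2)$ on which $y_1+y_2$ and $|y_1y_2|$ are constant, with $|y_1+y_2|\ge p^{n-e}$. Then the matrix
\[
\int_{|x|=p^\ell}V_x(y_1)V_x(y_2)\overline{V_x(y_3)V_x(y_4)}\,d^\times x
\]
is dominated on $\mathcal S$ by $O(n^3)\,\one[y_1y_2/y_3y_4\equiv1\bmod p^{\ell-e}]$.
\end{lemma}

\begin{proof}
Given complex numbers $c_\by$, put
\[
\mathcal Q_j:=\int_{|x|=p^\ell}\Big|\sum_\by c_\by F_j(x;y_1,y_2)\Big|^2d^\times x .
\]
By Theorem \ref{product}, the Hermitian form in question is at most $(\ell+1)\sum_j\mathcal Q_j$, and $\mathcal Q_j=0$ for $j<\ell-e$. The form $\mathcal Q_0$ has entries bounded by $1$. It occurs only when $\ell\le e$, and then the congruence in the lemma is vacuous. It therefore suffices to show, for $j\ge1$, that $\mathcal Q_j$ is dominated by $O(n)\,\one[y_1y_2/y_3y_4\equiv1\bmod p^j]$.

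Let $\Delta_\by$, $P_\by$ and $\mathcal G_\by$ be the quantities in Theorem \ref{product}(3), and put $\mathcal G=\sum_\by c_\by\mathcal G_\by$. The number $H$ does not depend on $\by$. The range of integration in \eqref{Fj} has volume $p^{-\ell}$ and is contained in $\{|\sigma|=p^{j-\ell}\}$. For fixed $\sigma$ in this set, the $x$ with $x\sigma\in p^{-j}+\OO$ have multiplicative volume $\zeta p^{-j}$. The Cauchy--Schwarz inequality thus gives
\[
\mathcal Q_j\le\zeta^3\int_{|\sigma|=p^{j-\ell}}|\mathcal G(\sigma^2/4)|^2\,|\sigma|\,d\sigma\le2\zeta^3\int_{\Q_p}|\mathcal G(z)|^2\,dz .
\]
In the second step we used that $\sigma\mapsto\sigma^2/4$ is at most two-to-one, with Jacobian $|\sigma/2|\ge|\sigma|$.

Since $\mathcal G$ is supported in one coset of $\OO$, the function $|\widehat{\mathcal G}|$ is constant on $\OO$. By Plancherel's theorem and \eqref{Ghat},
\[
\mathcal Q_j\ll\int_{|s|\ge1}|\widehat{\mathcal G}(s)|^2ds\le\sum_{i=0}^{n-j}\int_{|s|=p^i}\Big|\sum_\by c_\by\,g(s,\Delta_\by)\,\psi\Big(-\frac{P_\by}s\Big)V_s(P_\by)\Big|^2ds .
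\]
Fix $i$. By Lemma \ref{gauss}, only the $\by$ with $\Delta_\by\in p^{-i}\OO$ contribute. They fall into at most two classes $\mathcal C$ according to $\Delta_\by$ modulo $2p^{-i}\OO$. On each class, $g(s,\Delta_\by)$ is independent of $\by$ and its square has modulus at most $2/|s|$. Lemma \ref{orthogonality} now yields
\[
\mathcal Q_j\ll\sum_{i=0}^{n-j}\sum_{\mathcal C}\ \sum_{\substack{\by,\by'\in\mathcal C\\P_\by/P_{\by'}\equiv1\bmod p^{n-i}}}c_\by\overline{c_{\by'}} .
\]
As $n-i\ge j$, the Hermitian form on the right has the required entries.
\end{proof}

We can now prove Proposition \ref{padic} for any $n\ge1$. Sorting by the bottom row, $K_p$ is the disjoint union of the two families
\[
k=n(\beta)a(u)wn(z)w\quad(z\in\OO)\qquad\text{and}\qquad k=n(\beta)a(u)wn(z)\quad(z\in p\OO),
\]
where $\beta\in\OO$ and $u\in U$. On each family $dk=\frac p{p+1}\,d\beta\,d^\times u\,dz$. Using the last identity in \eqref{newvector} for the first family, we find that $\Phi_k(m)$ equals, respectively,
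\[
\pm\psi(p^{-n_2}\beta m)\,V_{p^{-n_1}z/u}(p^{-n}m)\qquad\text{and}\qquad\psi(p^{-n_2}\beta m)\,V_{p^{-n_2}z/u}(p^{-2n_2}m).
\]
Here $V_x=\pi(wn(x))\xi_0$ also when $n=1$. The signs and the factors $\psi$ cancel in $I_p$, because $m_1+m_2=m_3+m_4$.

In both families the subscript $x$ of $V$ satisfies $|x|\le p^{n_1}$, and the set of $k$ with $\max\{|x|,1\}=p^\ell$ has volume at most $p^{\ell-n_1}$. If $\ell=0$, then $V_x=\pm\pi(a(p^n))\xi_0$ is bounded by $1$, so this part of $I_p$ has entries $O(p^{-n_1})$. If $\ell\ge1$, then $n\ge2$ and $x$ is uniformly distributed on $p^{-\ell}U$. In this case we apply Lemma \ref{shell} with $y_i=p^{-n}m_i$ or $y_i=p^{-2n_2}m_i$, both of which satisfy $|y_1+y_2|\ge p^{n-e}$. Summing over $\ell$ proves Proposition \ref{padic}, and with it Theorem \ref{main}.

\section{Compact quotients}\label{sec:compact}

The proof of Proposition \ref{padic} applies to any irreducible unitary representation of $G(\Q_p)$ of infinite dimension and conductor $p^n$. For $n=2$ it gives the following inequality on $K_p$.

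\begin{lemma}\label{local}
Let $n=2$, let $\mathcal V$ be the span of $\pi(K_p)\xi_b$, and let $\Lambda$ be a linear functional on $\mathcal V$. Then the function $E(k):=\Lambda(\pi(k)\xi_b)$ satisfies $\lVert E\rVert_{L^4(K_p)}\le C\lVert E\rVert_{L^2(K_p)}$, where $C$ is absolute.
\end{lemma}

\begin{proof}
The action of $K_p$ on $\mathcal V$ factors through $\PGL_2(\mathbb F_p)$, so we may assume that $p$ is odd. The projection of $\xi_b$ to a non-zero subrepresentation is non-zero. It has the same invariance as $\xi_b$, so it is a multiple of $\xi_b$ by uniqueness of the newvector. Thus $\mathcal V$ is irreducible, as observed in \cite{Mar}, and hence $\dim\mathcal V\le p+1$.

Decompose $\mathcal V=\bigoplus_{m\bmod p}\mathcal V_m$, where $n(\beta)$ acts on $\mathcal V_m$ by $\psi(m\beta/p)$ for $\beta\in\OO$. Write $E=\sum_mE_m$ accordingly; this decomposition is orthogonal. For $m\ne0$, a vector in $\mathcal V_m$ is supported on $m/p+\OO$ and invariant under $a(1+p\OO)$. Since $\xi_b=\one_{p^{-1}U}$ has a non-zero component in $\mathcal V_m$, this space is the line spanned by $\one_{m/p+\OO}$. It follows that $\dim\mathcal V_0\le2$, and that $E_m(k)=\alpha_m\Phi_k(m)$ for some constant $\alpha_m$. Schur orthogonality gives
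\[
\int_{K_p}|\Phi_k(m)|^2\,dk=\frac{p-1}{\dim\mathcal V}\ge\frac12,\qquad\text{so}\qquad\sum_{m\ne0}|\alpha_m|^2\le2\lVert E\rVert_2^2 .
\]

Next, $E_0$ is a sum of at most two orthogonal functions, each transforming on the left under a character of the Borel subgroup of $\PGL_2(\mathbb F_p)$. These characters are non-trivial, since $\pi$ has no $K_0(p)$-fixed vector. Each function is also right invariant under the diagonal torus. It therefore vanishes on the Borel cosets of $1$ and $w$, and has constant modulus on their complement, which is a single double coset of volume $\frac{p-1}{p+1}$. Hence $\lVert E_0\rVert_4\ll\lVert E\rVert_2$.

Finally, let $\mathcal M$ be either $\{1,\dots,\frac{p-1}2\}$ or its negative, viewed in $\mathbb F_p$. By orthogonality under $n(\OO)$,
\[
\Big\lVert\sum_{m\in\mathcal M}E_m\Big\rVert_4^4=\sum_{h\in\mathbb F_p^\times}\int_{K_p}\Big|\sum_{\substack{m_1,m_2\in\mathcal M\\m_1+m_2=h}}\alpha_{m_1}\alpha_{m_2}\Phi_k(m_1)\Phi_k(m_2)\Big|^2dk .
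\]
For each $h$, lift the pairs to pairs of units with a common sum, and apply Proposition \ref{padic} with $e=0$. The right-hand side is then
\[
\ll\sum_{m_1+m_2=m_3+m_4}|\alpha_{m_1}\alpha_{m_2}\alpha_{m_3}\alpha_{m_4}|\Big(\frac1p+\one[m_1m_2=m_3m_4]\Big)\le3\Big(\sum_{m\neq0}|\alpha_m|^2\Big)^2,
\]
where the equations are in $\mathbb F_p$. For the term $1/p$ we used the Cauchy--Schwarz inequality for each $h$. For the other term we used that the sum and the product determine an unordered pair.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
Let $G'=\mathbf B^\times/\Q^\times$, viewed as an algebraic group, and let $\mathcal X=G'(\Q)\backslash G'(\A)$. Let $K$ now denote the compact open subgroup of the finite adelic points given by a maximal order. For $p\mid M$ we identify its $p$-component with $K_p$. The adelic lift of $f$ is a pure tensor. It is the newvector of a representation of conductor $p^2$ at each $p\mid M$, and it is fixed by the other components of $K$. Let $\varphi_b$ be its right translate by $(a(p))_{p\mid M}$.

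Fix $g\in\mathcal X$. As a function of any one component $k_p$ with $p\mid M$, $\varphi_b(gk)$ has the form considered in Lemma \ref{local}. We apply that lemma one prime at a time, using Minkowski's integral inequality to interchange the $L^2$- and $L^4$-norms. This gives
\[
\int_K|\varphi_b(gk)|^4\,dk\le C^{4\omega(M)}\Big(\int_K|\varphi_b(gk)|^2\,dk\Big)^2 .
\]
Let $\mathcal B$ be a fixed compact neighbourhood of the identity in $G'(\R)$. The interior elliptic estimate for the weight $k$ Laplacian gives $|\varphi_b(g)|^2\ll_A\int_{\mathcal B}|\varphi_b(gb)|^2\,db$. Since $\mathcal X$ is compact, the map $(b,k)\mapsto gbk$ from $\mathcal B\times K$ to $\mathcal X$ has multiplicity $O_{\mathbf B}(1)$. Thus $\int_K|\varphi_b(gk)|^2\,dk\ll_{\mathbf B,A}1$ uniformly in $g$. Integrating the displayed inequality over $g\in\mathcal X$ gives $\lVert f\rVert_4^4\ll_{\mathbf B,A}C^{4\omega(M)}$.
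\end{proof}

\begin{thebibliography}{DLMF}

\bibitem[Bar97]{Bar} E. M. Baruch, \emph{On Bessel distributions for $\mathrm{GL}_2$ over a $p$-adic field}, J. Number Theory \textbf{67} (1997), 190--202.

\bibitem[BM03]{BM} E. M. Baruch and Z. Mao, \emph{Bessel identities in the Waldspurger correspondence over a $p$-adic field}, Amer. J. Math. \textbf{125} (2003), 225--288.

\bibitem[Blo13]{Blo} V. Blomer, \emph{On the 4-norm of an automorphic form}, J. Eur. Math. Soc. \textbf{15} (2013), 1825--1852.

\bibitem[BK15]{BK} J. Buttcane and R. Khan, \emph{$L^4$-norms of Hecke newforms of large level}, Math. Ann. \textbf{362} (2015), 699--715.

\bibitem[Cog14]{Cog} J. W. Cogdell, \emph{Bessel functions for $\mathrm{GL}_2$}, Indian J. Pure Appl. Math. \textbf{45} (2014), 557--582.

\bibitem[DLMF]{DLMF} \emph{NIST Digital Library of Mathematical Functions}, Chapter 10.

\bibitem[Fis26]{Fis} M. Fischer, \emph{$L^4$-norms of automorphic forms in the depth aspect}, arXiv:2602.19646.

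\bibitem[GJ78]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978), 471--542.

\bibitem[GR07]{GR} I. S. Gradshteyn and I. M. Ryzhik, \emph{Table of integrals, series, and products}, 7th ed., Academic Press, 2007.

\bibitem[HL94]{HL} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. \textbf{140} (1994), 161--181, with an appendix by D. Goldfeld, J. Hoffstein and D. Lieman.

\bibitem[Ki26]{Ki} H. Ki, \emph{$L^4$-norms and sign changes of Maass forms}, Ann. of Math. \textbf{204} (2026), 741--775.

\bibitem[Kim03]{Kim} H. H. Kim, \emph{Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$}, J. Amer. Math. Soc. \textbf{16} (2003), 139--183, with Appendix 2 by H. H. Kim and P. Sarnak.

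\bibitem[Li10]{Li} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010), no. 4, 727--755.

\bibitem[LMY13]{LMY} S.-C. Liu, R. Masri and M. P. Young, \emph{Subconvexity and equidistribution of Heegner points in the level aspect}, Compos. Math. \textbf{149} (2013), 1150--1174.

\bibitem[Mar16]{Mar} S. Marshall, \emph{Local bounds for $L^p$ norms of Maass forms in the level aspect}, Algebra Number Theory \textbf{10} (2016), 803--812.

\bibitem[Sah17]{Sah} A. Saha, \emph{Hybrid sup-norm bounds for Maass newforms of powerful level}, Algebra Number Theory \textbf{11} (2017), 1009--1045.

\bibitem[Sch02]{Sch} R. Schmidt, \emph{Some remarks on local newforms for $\mathrm{GL}(2)$}, J. Ramanujan Math. Soc. \textbf{17} (2002), 115--147.

\bibitem[Sou84]{Sou} D. Soudry, \emph{The $L$ and $\gamma$ factors for generic representations of $\mathrm{GSp}(4,k)\times\mathrm{GL}(2,k)$ over a local non-Archimedean field $k$}, Duke Math. J. \textbf{51} (1984), 355--394.

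\bibitem[Wat08]{Wat} T. C. Watson, \emph{Rankin triple products and quantum chaos}, arXiv:0810.0425.

\bibitem[Zhu26]{Zhu} T. Zhu, \emph{The random wave conjecture for the fourth moment of Hecke--Maass forms}, arXiv:2612.39693.

\bibitem[Zyg74]{Zyg} A. Zygmund, \emph{On Fourier coefficients and transforms of functions of two variables}, Studia Math. \textbf{50} (1974), 189--201.

\end{thebibliography}
\end{document}
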